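\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\T{\mathbb{T}}
\def\X{\mathbb{X}}
\def\CH{\mathbb{C}\mathbb{H}}
\def\h{\mathfrak{h}}
\def\cH{\mathcal{H}}
\def\cY{\mathcal{Y}}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Wh}{Wh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Almost non-positively curved manifolds with bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

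\begin{abstract}
In every sufficiently large dimension, we construct a closed manifold $M$ with a $C^{1,1}$ Riemannian metric of non-positive curvature, such that $\pi_1(M)$ is not the fundamental group of any closed smooth non-positively curved manifold. For every $\e>0$, the manifold $M$ has a smooth metric with $-1\le K\le \e$, with diameter bounded above and injectivity radius bounded below independently of $\e$. So almost non-positive curvature does not imply non-positive curvature, even without collapse.
\end{abstract}

\maketitle

\section{Introduction}

When a curvature inequality holds up to a small error, one would like to know whether the error can be removed. For non-positive curvature, the basic result is due to Fukaya--Yamaguchi \cite{FY}, who confirmed a conjecture of Gromov: a closed $n$-manifold with diameter $\le D$ and $-1\le K\le \e(n,D)$ is covered by $\R^n$. Nilmanifolds show that such a manifold need not have a metric with $K\le 0$, but these examples collapse. If the volume is also bounded below and $\e$ is small enough, Cheeger--Gromov compactness produces a locally CAT(0) metric of class $C^{1,\alpha}$ whose curvature is bounded below. Nikolaev's theorem \cite{Nik} (see also \cite{KL}) approximates this metric by smooth ones, but it loses an $\e$ in the upper curvature bound.

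\vskip 10pt

\noindent{\bf Key Problem:} Can this last $\e$ be removed?
\begin{enumerate}
\item Given $n,D,v$, is there an $\e>0$ such that every closed $n$-manifold with $-1\le K\le\e$, diameter $\le D$ and volume $\ge v$ admits a smooth metric with $K\le0$?
\item Does every closed manifold with a $C^{1,1}$ metric of non-positive curvature admit a smooth metric of non-positive curvature?
\end{enumerate}

\vskip 10pt

Closed locally CAT(0) manifolds with no smooth non-positively curved metric were found by Davis--Januszkiewicz \cite{DJ}, Davis--Januszkiewicz--Lafont \cite{DJL} and Stadler \cite{St}. Their CAT(0) metrics have branching geodesics, and so have no lower curvature bound. A recent preprint \cite{OA} gives a $3$-manifold that has a metric without conjugate points but no metric with $K\le 0$. Cho--Lafont--Miller--Minemyer \cite{CLMM} construct metrics with $K\le\e$ and bounded volume on certain branched covers of manifolds modeled on $\mathbb H^m\times\mathbb H^n$. There the lower curvature bound tends to $-\infty$ as $\e\to0$, unless the normal injectivity radius of the branching locus is taken large. As far as we know, both parts of the Key Problem have remained open.

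\subsection*{Main result}
We show that both answers are negative, and that the obstruction lies in the fundamental group. A $C^{1,1}$ metric has a bounded curvature tensor defined almost everywhere, and curvature inequalities for such a metric are meant almost everywhere.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$, there is a closed smooth $n$-manifold $M$ with the following properties.
\begin{enumerate}
\item $M$ admits a $C^{1,1}$ Riemannian metric with $K\le0$.
\item There are $D,i_0>0$ such that, for every $\e>0$, $M$ admits a smooth metric with $-1\le K\le\e$, diameter $\le D$ and injectivity radius $\ge i_0$.
\item No closed manifold with a smooth metric of non-positive curvature has fundamental group isomorphic to $\pi_1(M)$.
\end{enumerate}
\end{theorem}

The dimensions that we obtain are large, and we have not tried to estimate them. We do not know what happens in low dimensions.

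\subsection*{The approach}
The main tool of \cite{CLMM} is a logarithmic cutoff. It interpolates between two warped products that agree to first order along a totally geodesic submanifold, with a curvature error of order $1/\log$. (Related cutoffs appear in \cite{BaH}.) We apply this cutoff in an \emph{angular} variable, around many subspaces at once. The result is a negatively curved metric near $0\in\C^q$ that contains many totally geodesic complex hyperbolic planes through the origin. Since the cutoff is scale invariant, the curvature is bounded but has no limit at the origin. We take the product of two such metrics. Then we use a doubly warped construction to extend each product of planes to a closed manifold $N$, an irreducible quotient of $\CH^2\times\CH^2$.

A finite group $\Phi$ acts on the resulting space and permutes the copies of $N$. In a smooth $\Phi$-invariant metric with $K\le0$, the rigidity of $N$ would force the complex hyperbolic planes to persist at a fixed point of $\Phi$. But $\Phi$ is so large that no $\Phi$-invariant curvature tensor is compatible with them. To make $\Phi$ visible in a fundamental group, we form a bundle over a flat manifold with holonomy $\Phi$. Finally, we close up the boundary using Ontaneda's Riemannian hyperbolization \cite{O}.

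\subsection*{Layout of the paper}
Section \ref{sec:groups} introduces $\Phi$ and $N$. Section \ref{sec:curv} develops the curvature formulas that we need. Section \ref{sec:construction} constructs $M$ and proves Theorem \ref{thm:main} (1) and (2). Section \ref{sec:obstruction} proves Theorem \ref{thm:main} (3). Two smoothing lemmas are collected in the Appendix.

\section{Finite groups and lattices}\label{sec:groups}

\subsection{The Weil representations}
Let $q\ge7$ be prime. Let $H$ be the Heisenberg group of order $q^3$, with center $\la\zeta\ra$, and set
$$\Phi=H\rtimes\SL_2(\F_q).$$
The element $\zeta$ is central in $\Phi$, and $|\Phi|<q^6$.

We recall some standard facts \cite{Ge}. For each $a\not\equiv0 \pmod q$, the group $H$ has a unique irreducible complex representation in which $\zeta$ acts by $e^{2\pi i a/q}$. It has dimension $q$, its character vanishes off the center, and it extends to a unitary representation of $\Phi$, the \emph{Weil representation}. Choose one element of $H$ in each coset $v\in H/\la\zeta\ra=\F_q^2$. The corresponding operators $P_v$ form a basis of $\End(\C^q)$. In any extension of the representation to $\Phi$, conjugation by $\phi\in\Phi$ sends $P_v$ to a unit multiple of $P_{\bar\phi v}$, where $\bar\phi$ is the image of $\phi$ in $\SL_2(\F_q)$.

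The first lemma is the well-known fact that $\Phi$ is a unitary $2$-design (see \cite{GAE}).

\begin{lemma}\label{lem:design}
Let $U$ be an orthogonal representation of $\Phi$ in which $\zeta$ has only the eigenvalues $e^{\pm2\pi i a/q}$, where $a\not\equiv 0$. Then $\dim U$ is a multiple of $2q$. If $\dim U=2q$, every $\Phi$-invariant homogeneous quartic polynomial on $U$ is a multiple of $|u|^4$.
\end{lemma}

\begin{proof}
Write $\zeta=\cos(2\pi a/q)+J\sin(2\pi a/q)$. Then $J$ is an invariant complex structure, and the first statement follows.

Suppose that $\dim U=2q$. Since $q\ge 7$, a $\zeta$-invariant quartic has bidegree $(2,2)$. So a $\Phi$-invariant quartic has the form $\la A(u\otimes u),u\otimes u\ra$, where $A\in\End(U\otimes_{\C} U)$ commutes with $\Phi$. The commutant of $H$ has basis $P_v\otimes P_v^{-1}$, and $\Phi$ permutes this basis with two orbits. Hence the commutant of $\Phi$ is spanned by the identity and the flip. Both of these give $|u|^4$.
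\end{proof}

We write $\pi_W$ for the orthogonal projection onto a subspace $W$.

\begin{lemma}\label{lem:orth}
Let $\delta>0$. If $q$ is sufficiently large, each Weil representation contains a complex $2$-plane $W$ with $\|\pi_{\phi W}\pi_W\|\le\delta$ for all $\phi\notin\la\zeta\ra$.
\end{lemma}

\begin{proof}
The trace of conjugation by $\phi$ on $\End(\C^q)$ is $|\tr\phi|^2$. It is at most the number of vectors fixed by $\bar\phi$, which is at most $q$ if $\bar\phi\ne1$. Hence $|\tr\phi|\le\sqrt q$ for all $\phi\notin\la\zeta\ra$.

Let $e_1,e_2$ be the first two columns of a Haar random unitary matrix. Each $\la\phi e_i,e_j\ra$ is a $2$-Lipschitz function of the matrix, and its mean has modulus at most $q^{-1/2}$. By concentration of measure \cite[Thm 5.17]{Me}, for large $q$ its modulus exceeds $\delta/2$ with probability at most $Ce^{-c\delta^2q}$, where $C,c>0$ are absolute. Since $|\Phi|<q^6$, some choice makes all these numbers at most $\delta/2$ in modulus. Let $W$ be the span of $e_1$ and $e_2$.
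\end{proof}

\subsection{An arithmetic lattice}\label{sec:lattice}
Normalize $\CH^2$ to have curvature in $[-4,-1]$, and let $\X=\CH^2\times\CH^2$. Let $\mu$ be a primitive $q$-th root of unity. The embeddings $\mu\mapsto e^{2\pi i/q}$ and $\mu\mapsto e^{6\pi i/q}$ give two of the $(q-1)/2\ge3$ real places of $\mathbb Q(\mu+\mu^{-1})$. Choose an integer $d$ of this field that is positive at these two places and negative at all the others.

The special unitary group over $\mathbb Z[\mu]$ of the form $|x_1|^2+|x_2|^2-d|x_3|^2$ is a cocompact irreducible lattice in $\SU(2,1)\times\SU(2,1)$. It contains $\diag(\mu,\mu^{-1},1)$, which we also call $\zeta$. This element fixes the standard base point $o\in\X$. It acts on the tangent spaces of the two factors by
\begin{equation}\label{eqn:zeta}
\diag(e^{2\pi i/q},e^{-2\pi i/q})\qquad\text{and}\qquad\diag(e^{6\pi i/q},e^{-6\pi i/q}).
\end{equation}

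Let $\Gamma$ be a principal congruence subgroup of large level, and set $\hat\Gamma=\Gamma\rtimes\la\zeta\ra$. Then $N=\X/\Gamma$ is a closed manifold on which $\zeta$ acts. By raising the level, we can make the injectivity radius of $N$ at $o$ as large as we like. By irreducibility, $\Gamma$ projects densely to each factor. By Margulis' normal subgroup theorem \cite{Mar}, it has finite abelianization.

\section{Curvature formulas}\label{sec:curv}

\subsection{Perturbing a metric}
We write $\Rm(X,Y)=\la R(X,Y)Y,X\ra$. For symmetric forms $A$ and $B$, set
$$(A\wedge B)(X,Y)=\tfrac12\big(A(X,X)B(Y,Y)+A(Y,Y)B(X,X)\big)-A(X,Y)B(X,Y).$$
This is non-negative when $A$ and $B$ are positive semi-definite.

Let $\tilde g=g+e$ be a second metric, and let $\nabla$ be the connection of $g$. Define covectors $D(X,Y)$ by
$$2D(X,Y)(Z)=\nabla_Xe(Y,Z)+\nabla_Ye(X,Z)-\nabla_Ze(X,Y).$$
For $g$-orthonormal $X,Y$, and $\sigma=X\wedge Y$, the standard comparison formulas are
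\begin{align}
\widetilde{\Rm}(X,Y)&=\Rm(X,Y)+L(e)(X,Y)+|D(X,Y)|_{\tilde g}^2\label{eqn:pert}\\
&\qquad-\la D(X,X),D(Y,Y)\ra_{\tilde g}+O(|R|\,|e|),\notag\\
L(e)(X,Y)&=-\tfrac12\sum\sigma^{\mu\nu}\sigma^{\kappa\lambda}\,\nabla_\nu\nabla_\lambda e_{\mu\kappa},\label{eqn:L}\\
\widetilde{\Hess}\,f(X,X)&=\Hess f(X,X)-D(X,X)(\tilde\nabla f).\label{eqn:hess}
\end{align}

\subsection{Block diagonal metrics}
Let $\lambda=\lambda_1\oplus\lambda_2$ be a metric on $U_1\times U_2$, where each block may depend on both variables. Fix a point $(y_1,y_2)$ at which $\lambda$ is smooth. Its \emph{slices} are the metrics $\lambda_1(\cdot,y_2)$ and $\lambda_2(y_1,\cdot)$. Let $\nabla_1$ and $\nabla_2$ denote differentiation along the two factors, using the product of the slices. At the chosen point, set
$$E=|\nabla_2\lambda_1|+|\nabla_1\lambda_2|+|\nabla_1\nabla_2\lambda_1|+|\nabla_1\nabla_2\lambda_2|.$$
Define a quadratic form on $TU_1\otimes TU_2$ by
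$$P(s)=\sum s^{ia}s^{jb}\big(\nabla_a\nabla_b(\lambda_1)_{ij}+\nabla_i\nabla_j(\lambda_2)_{ab}\big),$$
where $i,j$ refer to $U_1$ and $a,b$ refer to $U_2$.

\begin{lemma}\label{lem:block}
There is a constant $c_0>0$, depending only on the dimension, with the following property. Suppose that at the chosen point both slices have $K\le-1/4$, and that $P(s)\ge m|s|^2$ and $E^2\le c_0m$ for some $m\in[0,1]$. Then $\lambda$ has $K\le0$ at that point.
\end{lemma}

\begin{proof}
Apply \eqref{eqn:pert}, taking $g$ to be the product of the slices. Then $e=0$ at the point, and the $i$-th block of $e$ vanishes along the $i$-th slice. Write $\sigma=\sigma_1+s+\sigma_2$, with $\sigma_i\in\Lambda^2TU_i$ and $s\in TU_1\otimes TU_2$. Each $\sigma_i$ is decomposable. Using \eqref{eqn:L}, we get
\begin{align*}
K(\sigma)&\le-\tfrac14\big(|\sigma_1|^2+|\sigma_2|^2\big)-\tfrac12P(s)+CE\big(|\sigma_1|+|\sigma_2|\big)+CE^2\\
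&\le-\tfrac18\big(|\sigma_1|^2+|\sigma_2|^2\big)-\tfrac12m|s|^2+C'E^2\;\le\;-\tfrac18m+C'E^2.\qedhere
\end{align*}
\end{proof}

\subsection{Extending across a boundary}
A boundary with a single concave direction is compatible with upper curvature bounds \cite{ABB}. For smooth metrics with $K<0$, Wang--Zhu \cite{WZ} showed that such a boundary can be made convex. We need the following variant.

\begin{lemma}\label{lem:convexify}
Let $\Omega=\{f\le0\}$ be a compact domain in a manifold with a $C^{1,1}$ metric $g$ of non-positive curvature. Here $f$ is smooth and $0$ is a regular value. Suppose that at each boundary point, $\Hess f$ is positive definite on some hyperplane of $\ker df$.

Then for some $t_0>0$, the domain $\{f\le t_0\}$ has a $C^{1,1}$ metric with $K\le0$ that agrees with $g$ on $\Omega$, is smooth near the boundary, and has strictly convex boundary. If a finite group acts isometrically and preserves $\Omega$, the new domain and metric can be taken invariant.
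\end{lemma}

\begin{proof}
We first choose a smooth positive definite form $S$ near $\partial\Omega$ such that $S\wedge\Hess f>0$ on all $2$-planes in $\ker df$. This condition says that the two smallest eigenvalues of $\Hess f|_{\ker df}$, measured relative to $S$, have positive sum. At a given point, we achieve it by making $S$ small on the eigenvectors with positive eigenvalue. The condition is open and convex in $S$, so a partition of unity gives $S$. In the equivariant case, we average $f$ and $S$.

Let $\varphi(t)=At^3/(3t_0^2)$ for $t\ge0$, and $\varphi(t)=0$ for $t\le0$. On $[0,t_0]$ we have
$$\varphi'\le A,\qquad \varphi\le t_0\varphi',\qquad \varphi''\ge2\varphi'/t_0.$$
Put $\tilde g=g+2\varphi(f)S$. For a $2$-plane $\sigma$, let $\nu$ be the norm of $df|_\sigma$. By \eqref{eqn:pert},
\begin{align*}
\widetilde{\Rm}&=\Rm-2\varphi''\,(df^2\wedge S)-2\varphi'\,(S\wedge\Hess f)-(\varphi')^2|df|_{\tilde g}^2\,(S\wedge S)+O_A(\varphi'\nu+\varphi)\\
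&\le-\varphi'\Big(\frac{c\,\nu^2}{t_0}+c-C_A\nu-C_At_0\Big).
\end{align*}
Here $c>0$ does not depend on $A$ or $t_0$, and $C_A$ does not depend on $t_0$. For fixed $A$ and small $t_0$, this gives $\widetilde{\Rm}\le-c\varphi'/2$.

By \eqref{eqn:hess}, along $\{f=t_0\}$ we have
$$\widetilde{\Hess}\,f=\Hess f+A|df|^2_{\tilde g}\,S+O_A(t_0)\qquad\text{on }\ker df.$$
This is positive definite if we take $A$ large and then $t_0$ small. The curvature is bounded away from zero near $\{f=t_0\}$, so we can smooth the metric there by Lemma \ref{lem:mollify}.
\end{proof}

The next lemma is of a standard type (compare \cite{PV}).

\begin{lemma}\label{lem:funnel}
Let $B$ be closed, and let $dt^2+g_t$ be a smooth metric on $B\times[0,t_1]$ with $K\le0$ and $\partial_tg_t\ge0$. Then $B\times[0,\infty)$ has a smooth metric with $K\le0$ that agrees with the given one near $t=0$. After rescaling, it has the form $dr^2+e^{2r}g_B$ outside a compact set.
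\end{lemma}

\begin{proof}
Alter $g_t$ for $t\ge t_1/2$, and extend it, so that it is constant for $t\ge t_1$. Let $\psi$ be a smooth convex function that vanishes near $0$ and has $\psi'=A$ for $t\ge t_1/2$. Consider $\hat g=dt^2+e^{2\psi}g_t$, and write $\mathrm{II}=\frac12\partial_tg_t$. For $X,Y$ tangent to $B$, the Gauss, Codazzi and Riccati equations give
\begin{align*}
e^{-2\psi}\,\widehat{\Rm}(X,Y+c\,\partial_t)&=\Rm(X,Y+c\,\partial_t)-c^2\big((\psi''+\psi'^2)g_t+2\psi'\,\mathrm{II}\big)(X,X)\\
&\quad-\big((e^{2\psi}-1)\,\mathrm{II}\wedge\mathrm{II}+e^{2\psi}(2\psi'\,\mathrm{II}\wedge g_t+\psi'^2g_t\wedge g_t)\big)(X,Y).
\end{align*}
For $t\le t_1/2$, every term is non-positive. For $t\ge t_1/2$, the formula shows that the sectional curvature is $-A^2+O(A)$. Take $A$ large, and multiply $\hat g$ by $A^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} (1) and (2)}\label{sec:construction}

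\subsection{Many complex hyperbolic planes through one point}
Fix a small absolute constant $\e_0>0$, and let $\chi$ and $\delta_0$ be given by Lemma \ref{lem:log}. Choose $\delta>0$ small compared with $\delta_0^3$, and then choose $q$ by Lemma \ref{lem:orth}.

Let $V=\C^q$ be the Weil representation with $a=1$ or $a=3$, and let $W\subset V$ be given by Lemma \ref{lem:orth}. Write $W_j$, for $j\in\Phi/\la\zeta\ra$, for the translates of $W$, and $\pi_j$ for the corresponding projections. Identify $W$ with $\C^2=T_o\CH^2$ by conjugating the second coordinate. Under this identification, the scalar action of $\zeta$ on $W$ becomes the action in \eqref{eqn:zeta}. Let $\omega$ be the K\"ahler form of this $\C^2$, let $\omega_j$ be its translate to $W_j$, and set $\vartheta_j=\omega_j(\pi_jz,\pi_j\,dz)$.

Give $V$ the real hyperbolic metric
$$\h=|dz|^2-\frac{(z\cdot dz)^2}{1+|z|^2}.$$
On $W_j$, the metric $\h+\vartheta_j^2$ is that of $\CH^2$, written in polar coordinates with $|z|=\sinh r$. Write $z=x+w$, with $x\in W_j$ and $w\perp W_j$, and put $\xi=x/\sqrt{1+|w|^2}$. The warped product
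\begin{equation}\label{eqn:tube}
T_j=(1+|w|^2)\,g_{\CH^2}(\xi)+\h(w)=\h+\frac{\vartheta_j^2}{1+|w|^2}
\end{equation}
has curvature in $[-4,-1]$. It is invariant under $\SU(2,1)$ acting on $\xi$. The distance from the origin in $T_j$ is $r=\operatorname{arcsinh}|z|$, and
\begin{equation}\label{eqn:hessT}
\Hess|w|^2=2|dw|^2+2|w|^2\,T_j .
\end{equation}

The metrics $T_j$ and $\h$ agree to first order along $W_j^\perp$. We interpolate between them logarithmically, for all $j$ at once:
$$g=\h+\sum_j\chi_j\cdot(T_j-\h),\qquad\text{where }\ \chi_j(z)=\chi\big(|\pi_jz|/|z|\big).$$
This metric is $\Phi$-invariant, of class $C^{1,1}$, and smooth away from $0$. Fix $j$, and for $\tau\in[0,1]$ set $g^\tau=(1-\tau)T_j+\tau g$.

\begin{proposition}\label{prop:cone}
There is a $\rho_0>0$ such that the following hold on $\{|w|\le\rho_0\}$, for all $\tau\in[0,1]$.
\begin{enumerate}
\item $g=T_j$ wherever $r\ge1$, and $|\nabla^k(g-T_j)|\le C|w|^{2-k}$ for $k=0,1,2$.
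\item $g^\tau$ has $K\le-1/2$.
\item $\Hess|w|^2\ge|dw|^2+|w|^2g^\tau$ and $\Hess r^2\ge g^\tau$, where the Hessians are those of $g^\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $|w|\le\delta_0|z|/2$, then $\chi_j=1$, and $|\pi_iz|\le\delta_0|z|$ for all $i\ne j$. So $g=T_j$ there, and all the statements hold. We may therefore assume that $|z|\le2|w|/\delta_0\le2\rho_0/\delta_0$. This region is as small as we like, and (1) follows.

Call $i$ \emph{active} at $z$ if $|\pi_iz|\ge\delta_0|z|$. Any sum of at most $1+2/\delta_0^2$ distinct projections $\pi_i$ has norm at most $2$, since $\delta$ is small. Hence at most $2/\delta_0^2$ indices are active, and
\begin{equation}\label{eqn:active}
\sum_{i\text{ active}}|\pi_iX|^2\le2|X|^2\qquad\text{for every }X.
\end{equation}

For (2), write $g^\tau=|dz|^2+e+O(|z|^4)$, where
$$e=-(z\cdot dz)^2+\sum_i\chi_i^\tau\vartheta_i^2 .$$
Here $\chi_i^\tau=\tau\chi_i$ for $i\neq j$, and $\chi_j^\tau=1-\tau+\tau\chi_j$. By \eqref{eqn:pert}, the curvature of the plane spanned by Euclidean orthonormal vectors $X,Y$ is $L(e)(X,Y)+O(|z|^2)$. Direct computation gives $L((z\cdot dz)^2)=1$ and $L(\vartheta_i^2)=-3\omega_i(X,Y)^2$. We also have
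$$|\nabla^k\chi_i|\le C\e_0|\pi_iz|^{-k}\quad(k=1,2),\qquad|\vartheta_i(X)|\le|\pi_iz|\,|\pi_iX|,\qquad|\partial_Y\vartheta_i(X)|\le|\pi_iX|\,|\pi_iY|,$$
where $C$ is absolute. So the terms in which $\chi_i$ is differentiated contribute at most $C\e_0(|\pi_iX|^2+|\pi_iY|^2)$. They vanish unless $i$ is active. By \eqref{eqn:active},
$$L(e)(X,Y)\le-1+4C\e_0\le-3/4 .$$
This proves (2) for small $\rho_0$.

For (3), the bound on $\Hess r^2$ holds because $\Hess r^2=2|dz|^2+O(|z|^2)$. By \eqref{eqn:hess}, the Hessian of $|w|^2$ differs from \eqref{eqn:hessT} by $-\tau\Delta+O(|w|^4)$, where
$$\Delta(X,X)=2\,\partial_Xe'(X,w)-\partial_we'(X,X),\qquad e'=(\chi_j-1)\vartheta_j^2+\sum_{i\ne j}\chi_i\vartheta_i^2 .$$
Let $X\in W_j$ be a unit vector. Each term with $i\ne j$ contains the factor $\vartheta_i(X)$, which is at most $\delta|z|$. Together, these terms contribute at most $C\delta\,\delta_0^{-2}|z|\,|w|\le2C\delta\,\delta_0^{-3}|w|^2$, with $C$ absolute. The only term with $i=j$ is $-(\partial_w\chi_j)\vartheta_j(X)^2$. It is supported where $|x|\le|w|$, and so it is at most $\e_0|w|^2$ in absolute value.

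Thus $|\Delta(X,X)|\le|w|^2/4$. Since $\Delta=O(|w|^2)$ on all vectors, an arbitrary $X$ satisfies
$$|\Delta(X,X)|\le\tfrac12|w|^2|X|^2+C'|w|^2|dw(X)|^2 .$$
Comparing with \eqref{eqn:hessT} proves (3) for small $\rho_0$.
\end{proof}

\subsection{A doubly warped metric on the tubes}
Carry out this construction for $a=1$ and $a=3$, and call the results $(V_1,g_1)$ and $(V_2,g_2)$. From now on, subscripts $1$ and $2$ refer to these two factors. The product $g_1\oplus g_2$ has $K\le0$ near the subspace $W_1\oplus W_2\cong\X$. We deform it, away from the origin, to a metric that is invariant under $\Gamma$. Set
$$a_i=|w_i|^2,\qquad\rho^2=a_1+a_2,\qquad t^2=r_1^2+r_2^2,$$
and work on $\{\rho\le\rho_0\}$.

Let $b$ be a smooth non-decreasing function with $b=0$ on $(-\infty,1]$ and $b=1$ on $[2,\infty)$. Like every non-negative function with bounded second derivative, it satisfies $(b')^2\le Cb$. Let $u\ge0$ be smooth, with $u(s)=1+s^2$ for $s\le2$ and $u(s)=0$ for $s\ge3$. For small $\kappa,\eta>0$ and large $L$, define
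\begin{align*}
\alpha_1&=\kappa\eta\;b(r_1)\big(1-b(r_1/2L)\big)\,u(r_2),\\
\beta_1&=\eta\,\big[\,b(r_2)+(1-b(r_2))\,b(r_1/L)\,\big],\\
\tau_1&=1-b(r_2/L).
\end{align*}
Define $\alpha_2,\beta_2,\tau_2$ by exchanging $r_1$ and $r_2$. Our metric is
$$\lambda=F_1\,g_1^{\tau_1}\oplus F_2\,g_2^{\tau_2},\qquad F_1=1+a_1\alpha_1+a_2\beta_2,\qquad F_2=1+a_2\alpha_2+a_1\beta_1 .$$
The functions $\beta_i$ give the mixed planes enough negative curvature to absorb the variation of $\tau_i$. The functions $\alpha_i$ absorb the error caused by turning on the $\beta_i$.

The metric $\lambda$ is $\zeta$-invariant, and it is smooth off $\{z_1=0\}\cup\{z_2=0\}$. Setting $R=6L$, we have
\begin{equation}\label{eqn:ends}
\lambda=g_1\oplus g_2\ \text{ for }t\le1,\qquad\quad\lambda=(1+\eta a_2)T_1\oplus(1+\eta a_1)T_2\ \text{ for }t\ge R .
\end{equation}
Here $T_i$ is the metric \eqref{eqn:tube} on $V_i$ associated to $W_i$. The second expression is invariant under $\Gamma$ acting on $(\xi_1,\xi_2)$.

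\medskip
\noindent\underline{\bf Claim 1:} If we choose $\kappa$ small, then $\eta$ small, and then $L$ large, the metric $\lambda$ has $K\le0$.
\medskip

In this proof, constants do not depend on $\kappa$, $\eta$ or $L$. The functions $F_i$ are within $C\eta$ of $1$ in the $C^2$ norm. So the slices have $K\le-1/4$, by Proposition \ref{prop:cone} (2). We will apply Lemma \ref{lem:block} with $m$ equal to a fixed multiple of
$$m_0=a_1(\alpha_1+\beta_1)+a_2(\alpha_2+\beta_2).$$

First ignore the variation of the $\tau_i$, and differentiate using the connection of $g_1^{\tau_1}\oplus g_2^{\tau_2}$. We have
\begin{equation}\label{eqn:first}
|d\alpha_1|^2+|d\beta_1|^2+|\nabla_1\nabla_2\alpha_1|^2+|\nabla_1\nabla_2\beta_1|^2\le C\eta\,(\alpha_1+\beta_1).
\end{equation}
Indeed, where $r_2\ge2$ this is clear, because $\beta_1=\eta$. Where $r_2\le2$ we have $1\le u\le5$, and it follows by applying the inequality $(b')^2\le Cb$ and its analogue for $1-b$. Since $|da_i|^2\le Ca_i$, the estimate \eqref{eqn:first} and its counterpart for the second factor give
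\begin{equation}\label{eqn:E}
|dF_i|^2+|\nabla_1\nabla_2F_i|^2\le C\eta\,m_0 .
\end{equation}

Next we estimate $P$. The function $a_1$ contributes $a_1\Hess_2\alpha_1$ to $\Hess_2F_1$, and it contributes $\Hess_1(a_1\beta_1)$ to $\Hess_1F_2$. By Proposition \ref{prop:cone} (3) and the inequality $|da_1|\le2\sqrt{a_1}\,|dw_1|$,
$$\Hess_1(a_1\beta_1)\ge a_1(\beta_1-\theta)\,g_1^{\tau_1},\qquad\text{where }\ \theta=\frac{4|d_1\beta_1|^2}{\beta_1}+|\Hess_1\beta_1| .$$
The error $\theta$ vanishes unless $r_2\le2$ and $L\le r_1\le2L$, and it is at most $C\eta/L$. Let $\ell$ be the least eigenvalue of $\Hess_2\alpha_1$. We check that
\begin{equation}\label{eqn:margin}
\ell+\beta_1-\theta\ge\tfrac1{10}(\alpha_1+\beta_1).
\end{equation}
There are two cases.
\begin{itemize}
\item Where $r_2\ge2$, we have $\beta_1=\eta$, $\theta=0$ and $|\ell|+\alpha_1\le C\kappa\eta$. So \eqref{eqn:margin} holds for small $\kappa$.
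\item Where $r_2\le2$, we have $\ell\ge\alpha_1/5$, by Proposition \ref{prop:cone} (3). On the support of $\theta$ we also have $\alpha_1\ge\kappa\eta$. So \eqref{eqn:margin} holds for large $L$.
\end{itemize}
The same estimate holds for the contributions of $a_2$. Hence the terms of $P(s)$ that come from $\Hess_2F_1$ and $\Hess_1F_2$ add up to at least $\frac1{10}m_0|s|^2$, where the norm is that of $g_1^{\tau_1}\oplus g_2^{\tau_2}$. Passing to the connection of the slices changes these Hessians, and the mixed derivatives of $\lambda$, by $O(|dF_1|^2+|dF_2|^2)$. This is $O(\eta m_0)$, by \eqref{eqn:E}.

It remains to account for the variation of the $\tau_i$. By Proposition \ref{prop:cone} (1), differentiating $\tau_1$ contributes $O(a_1/L)$ to both $P$ and $E^2$. This happens only where $L\le r_2\le2L$. There $\beta_1=\eta$, so $a_1\le m_0/\eta$. The same applies to $\tau_2$. Altogether,
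$$P(s)\ge\Big(\frac1{20}-C\eta-\frac C{\eta L}\Big)m_0|s|^2,\qquad\quad E^2\le C\Big(\eta+\frac1{\eta L}\Big)m_0 .$$
Lemma \ref{lem:block} now proves {\bf Claim 1}. We fix $\kappa$, $\eta$ and $L$ from now on.

\medskip
\noindent\underline{\bf Claim 2:} For small $\rho$, the Hessians with respect to $\lambda$ satisfy
\begin{equation}\label{eqn:convex}
\Hess\rho^2\ge\big(c\min(\beta_1,\beta_2)\,\rho^2-C\rho^3\big)\lambda,\qquad\quad\Hess t^2\ge\tfrac12\lambda\ \text{ on }\{t\le R+1\}.
\end{equation}
\medskip

We apply \eqref{eqn:hess}, comparing $\lambda$ with $g_1^{\tau_1}\oplus g_2^{\tau_2}$, where the $\tau_i$ are frozen at the given point. Then $D=O(\rho)$, so the second inequality follows from Proposition \ref{prop:cone} (3).

For the first, let $X=X_1+X_2$ be a unit vector, and let $Z$ be the $\lambda$-gradient of $a_1$. Then
$$-D(X,X)(Z)=-\frac{dF_1(X)\,da_1(X)}{F_1}+\tfrac12dF_1(Z)|X_1|^2+\tfrac12dF_2(Z)|X_2|^2+O(\rho^3).$$
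The first term is at least $-|dw_1(X)|^2-C\rho^4$. Moreover $dF_1(Z)\ge-C\rho^3$ and $dF_2(Z)\ge a_1\beta_1-C\rho^3$. So Proposition \ref{prop:cone} (3) gives
$$\Hess a_1(X,X)\ge a_1|X_1|^2+\tfrac12a_1\beta_1|X_2|^2-C\rho^3 .$$
Adding the corresponding estimate for $a_2$ proves {\bf Claim 2}.

\subsection{A compact domain}
Fix $t_*\in(0,1)$ with $\sinh t_*<\rho_0/2$. Fix a smooth positive function $S_0$ on $[1,\infty)$ that has $S_0'<0$ on $[1,R+1)$ and is constant afterwards.

For small $\e_1>0$, choose a function $S$ on $(t_*,\infty)$ with $S'<0$ on $(t_*,1]$ and $S=\e_1S_0$ on $[1,\infty)$. We require that, in the $(t,\rho^2)$-plane, the graph of $S$ and the ray $\{t=t_*,\ \rho\ge t_*/10\}$ join to form a smooth curve.

Consider the union of the ball $\{t\le t_*\}$ and the $\Phi$-translates of the tube $\{t>t_*,\ \rho^2\le S(t)\}$. The tube lies in the cone $\{\rho\le|(z_1,z_2)|/10\}$, so its translates are disjoint by Lemma \ref{lem:orth}. By \eqref{eqn:ends}, the metric $g_1\oplus g_2$ on the ball and the translates of $\lambda$ fit together. They define a $\Phi$-invariant metric on a neighborhood of this union.

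Now choose $\Gamma$ so that $N$ has injectivity radius greater than $R+3$ at $o$. Cut the tube where $(\xi_1,\xi_2)\in\X$ has distance $R+2$ from $o$. Replace its outer part by
$$\big(N\setminus B(o,R+2)\big)\times\{(w_1,w_2):\rho^2\le S(R+1)\},$$
which carries the $\Gamma$-invariant metric from \eqref{eqn:ends}. The element $\zeta$ acts isometrically on this piece, so we can perform the replacement equivariantly on all the translates.

The result is a compact $4q$-manifold $\Omega$ with an action of $\Phi$. It is a regular neighborhood of a wedge of copies of $N$, which $\Phi$ permutes. A slight enlargement of $\Omega$ carries an invariant $C^{1,1}$ metric with $K\le0$.

\medskip
\noindent\underline{\bf Claim 3:} For small $\e_1$, the domain $\Omega$ satisfies the hypothesis of Lemma \ref{lem:convexify}.
\medskip

Where $t\le1$, the metric is a product. So $\Hess\rho^2\ge0$, and $\Hess t>0$ on $\ker dt$, by Proposition \ref{prop:cone} (3). Locally, the boundary is given by $f=\Psi(t,\rho^2)=0$, with $\partial_1\Psi>0$ and $\partial_2\Psi\ge0$. On $\ker dt\cap\ker d\rho^2$ we have
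$$\Hess f=\partial_1\Psi\,\Hess t+\partial_2\Psi\,\Hess\rho^2>0 ,$$
and this subspace has codimension at most one in $\ker df$.

Where $1\le t\le R+1$, take $f=\rho^2-\e_1S_0(t)$. On $\ker dt$ we have
$$\Hess f=\Hess\rho^2+\e_1|S_0'|\Hess t .$$
For $t\le R$, this is at least $(c\,\e_1-C\e_1^{3/2})\lambda$, by \eqref{eqn:convex}. For $t\ge R$, and on the rest of the boundary, we have $\beta_1=\beta_2=\eta$. There $\Hess\rho^2$ is already positive definite, again by \eqref{eqn:convex}. This proves {\bf Claim 3}.

\subsection{Closing up}
We use the following result of Ontaneda. It describes the cap that is constructed in the proof of Theorem A of \cite{O}, before a cusp is attached to it. See also \cite[Thm 1.1]{Bel}, where this construction is applied to cross-sections that are not almost flat.

\begin{theorem}[{\cite[Sec 11]{O}}]\label{thm:Ont}
Let $(B,g_B)$ be a closed connected Riemannian manifold that bounds a compact smooth manifold, and suppose that $\Wh(\pi_1B)=0$. Then for arbitrarily large $r_0$, there is a compact negatively curved Riemannian manifold with boundary $B$, which has a boundary collar isometric to $B\times[r_0,r_0+1)$ with the metric $dr^2+e^{2r}g_B$.
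\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} (1) and (2)]
Apply Lemma \ref{lem:convexify} equivariantly, and continue to write $\Omega$ for the enlarged domain. Every finite group is the holonomy group of a closed flat manifold \cite{AK}. So $\Phi$ acts freely and isometrically on a flat torus $\T^k$ for some $k$, and hence for every larger $k$. Set
$$Z=(\Omega\times\T^k)/\Phi,\qquad\quad n=\dim Z=4q+k .$$

The manifold $Z$ has a $C^{1,1}$ metric with $K\le0$ and convex boundary. It is locally CAT(0) by Lemma \ref{lem:mollify}. So $\pi_1Z$ is a torsion-free CAT(0) group, and $\Wh(\pi_1Z)=0$ by Bartels--L\"uck \cite{BL}. Since $Z$ is a regular neighborhood of a spine of codimension $4q-8\ge3$, its boundary $B$ is connected and $\pi_1B\cong\pi_1Z$.

Apply Lemma \ref{lem:funnel} to a collar of $B$. Truncate the resulting end at a large value $r_0$, and attach the manifold from Theorem \ref{thm:Ont}. This gives a closed $n$-manifold $M$ with a $C^{1,1}$ metric of non-positive curvature, proving (1).

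By Lemma \ref{lem:mollify}, this metric is a $C^1$-limit of smooth metrics with $-C\le K\le\e$, where $C$ is fixed and $\e\to0$. Their diameters and volumes converge, so Cheeger's lemma bounds their injectivity radii below. Rescaling by a fixed factor proves (2).
\end{proof}

\begin{remark}\label{rmk:inj}
The manifold $M$ is locally CAT(0), and it contains a locally convex copy of $Z$. Hence $M$ is aspherical, and $\pi_1Z\to\pi_1M$ is injective \cite[II.4.14]{BH}.
\end{remark}

\section{Proof of Theorem \ref{thm:main} (3)}\label{sec:obstruction}

Suppose that $M'$ is a closed smooth non-positively curved manifold with $\pi_1M'\cong\pi_1M$. Both manifolds are aspherical, so $\dim M'=4q+k$. Let $\cH$ be the universal cover of $M'$. By Remark \ref{rmk:inj}, the group $G=\pi_1Z$ acts on $\cH$ properly and by semisimple isometries.

The subgroup $A=\pi_1\T^k$ is normal in $G$. The quotient $G/A$ is the group of all lifts of elements of $\Phi$ to the universal cover of $\Omega$. It contains $\Phi$, as the stabilizer of a lift of the wedge point. It also contains $\hat\Gamma$, which stabilizes a lift of $N$ through that point. These two subgroups share the element $\zeta$. Moreover, $\Gamma\subset\pi_1\Omega$ is a subgroup of $G$ that commutes with $A$.

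By the flat torus theorem \cite[II.7.1]{BH}, the minimal set of $A$ is a closed convex subset $\cY\times\R^k$ of $\cH$. The group $G$ preserves the splitting, and $A$ acts trivially on $\cY$. So $G/A$ acts isometrically on $\cY$. The group $\Gamma$ acts on $\R^k$ by translations, and hence trivially, because its abelianization is finite. We identify $\cY$ with the $\Gamma$-invariant convex subset $\cY\times\{0\}$ of $\cH$. Note that $\dim\cY\le4q$.

\medskip
\noindent\underline{\bf Claim 1:} There is a $\hat\Gamma$-equivariant map $f\colon\X\to\cY$ that is smooth as a map to $\cH$, and whose restriction to each factor $\CH^2$ is a homothetic immersion.
\medskip

By Eells--Sampson \cite{ES}, there is a $\Gamma$-equivariant harmonic map $\X\to\cH$, and it minimizes energy. Compose it with the nearest point projection to $\cY$, and call the result $f_0$. Let $f$ be the pointwise barycenter of the $q$ maps $\zeta^jf_0\zeta^{-j}$. Neither operation increases energy. So $f$ is also a minimizer, and is therefore smooth and harmonic. By construction, it is $\hat\Gamma$-equivariant.

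We now use the Bochner formula for products, as in geometric superrigidity \cite{MSY}. Let $d_if$ and $\mathfrak t_i$ be the differential and the tension field of $f$ along the $i$-th factor, so that $\mathfrak t_1+\mathfrak t_2=0$. For orthonormal frames $e_i$ and $e_a$ of the two factors,
$$\tfrac12\Delta_1|d_2f|^2=|\nabla_1d_2f|^2+\la\nabla_2\mathfrak t_1,d_2f\ra-\sum_{i,a}\Rm(f_*e_i,f_*e_a).$$
Integrate over $N$. After integration by parts, the middle term becomes $\int|\mathfrak t_1|^2$. All three integrals on the right are then non-negative, so $\nabla_1d_2f=0$.

It follows that the form induced by $f$ on either factor is independent of the other variable. This form is invariant under the projection of $\Gamma$, which is dense. So it is a constant multiple of the metric of $\CH^2$. If one of the constants were zero, $f$ would factor through the other copy of $\CH^2$. The action of $\Gamma$ on that copy is not proper, whereas its action on $\cH$ is. This proves {\bf Claim 1}.

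\medskip

We recall some facts about closed convex sets \cite[Sec 1]{CG}. The relative interior $\cY^\circ$ is a smooth totally geodesic submanifold of $\cH$. A segment from a point of $\cY^\circ$ to a point of $\cY$ lies in $\cY^\circ$, except possibly for its endpoint. At a point of $\cY\setminus\cY^\circ$, the directions pointing into $\cY^\circ$ lie in an open half-space.

The last fact shows that the barycenter of finitely many points of $\cY^\circ$ lies in $\cY^\circ$. Hence $\Phi$ fixes some point $p\in\cY^\circ$. It acts orthogonally on $U=T_p\cY^\circ$, and it preserves the curvature tensor there. For $a=1,3$, let $U_a\subset U$ be the largest subspace on which $\zeta$ has only the eigenvalues $e^{\pm2\pi ia/q}$.

\medskip
\noindent\underline{\bf Claim 2:} We have $U=U_1\oplus U_3$ and $\dim U_1=\dim U_3=2q$. Moreover, $f(o)=p$.
\medskip

Let $\operatorname{mid}\colon\cH\to\cH$ send a point to the midpoint of the segment joining it to $p$. This is a diffeomorphism. It maps $\cY$ into $\cY^\circ$, and on $\cY$ it commutes with $\zeta$. So $\operatorname{mid}\circ f$ is a $\zeta$-equivariant map to $\cY^\circ$ that is an immersion on each factor.

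By \eqref{eqn:zeta}, the action of $\zeta$ on the tangent space of $\cY^\circ$ at $\operatorname{mid}(f(o))$ has $e^{\pm2\pi i/q}$ and $e^{\pm6\pi i/q}$ among its eigenvalues. The segment from this point to $p$ is fixed by $\zeta$. Parallel transport along it shows that $U_1$ and $U_3$ are non-zero.

These two subspaces are $\Phi$-invariant, because $\zeta$ is central. By Lemma \ref{lem:design}, each has dimension at least $2q$. Since $\dim U\le4q$, the first assertion follows. In particular, $\zeta$ fixes no non-zero vector of $U$, so $p$ is its only fixed point in $\cY$. Thus $f(o)=p$, which proves {\bf Claim 2}.

\medskip

\begin{proof}[Proof of Theorem \ref{thm:main} (3)]
Let $Q\subset\X$ be the first factor through $o$. The differential of $f$ maps $T_oQ$ equivariantly into $U_1$. The second fundamental form of $f|_Q$ at $o$ is a $\zeta$-equivariant map $\operatorname{Sym}^2T_oQ\to U$. The eigenvalues of $\zeta$ on the source are $1$ and $e^{\pm4\pi i/q}$. Since $q\ge7$, none of them occurs in $U$. So the second fundamental form vanishes at $o$.

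By the Gauss equation, there is a constant $c>0$ such that
\begin{equation}\label{eqn:gauss}
K_{\cH}(df(\sigma))=c\,K_{\CH^2}(\sigma)\qquad\text{for every $2$-plane }\sigma\subset T_oQ .
\end{equation}

Let $J$ be the complex structure on $U_1$ determined by $\zeta$. The quartic $u\mapsto\Rm(u,Ju)$ is $\Phi$-invariant. By Lemma \ref{lem:design}, all the planes $\operatorname{span}(u,Ju)$ in $U_1$ therefore have the same curvature.

On the other hand, \eqref{eqn:zeta} shows that $J$ corresponds under $df$ to the map $\diag(i,-i)$ of $T_oQ=\C^2$. For $u=(1,0)$, the plane spanned by $u$ and $Ju$ is a complex line of $\CH^2$, and it has curvature $-4$. For $u=(1,1)$, this plane is totally real, and it has curvature $-1$. This contradicts \eqref{eqn:gauss}, so $M'$ does not exist.
\end{proof}

\appendix
\section{Cutoffs and smoothings}

The first lemma is a smooth form of the logarithmic cutoff used in \cite[Sec 4]{CLMM}.

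\begin{lemma}\label{lem:log}
For every $\e_0>0$, there are $\delta_0\in(0,1/2)$ and a smooth function $\chi\colon[0,1]\to[0,1]$ such that
\begin{enumerate}
\item $\chi=0$ on $[0,\delta_0]$, and $\chi=1$ on $[1/2,1]$;
\item $\theta|\chi'(\theta)|+\theta^2|\chi''(\theta)|\le\e_0$ for all $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $b$ as in Section \ref{sec:construction}, set
$$\chi(\theta)=b\left(1+\frac{\ln(\theta/\delta_0)}{\ln(1/(2\delta_0))}\right).$$
The left side of (2) is $O(1/\ln(1/\delta_0))$, which tends to zero with $\delta_0$.
\end{proof}

\begin{lemma}\label{lem:mollify}
Let $g$ be a $C^{1,1}$ metric with $K\le K_0$ near a compact set. Near this set, $g$ is a $C^1$-limit of smooth metrics $g_i$ that have uniformly bounded curvature and satisfy $K\le K_0+o(1)$. The same curvature bounds hold for $\psi g_i+(1-\psi)g$, where $\psi$ is any fixed smooth function with values in $[0,1]$. If a finite group acts isometrically, the $g_i$ can be taken invariant. If $K_0=0$, then $g$ is locally {\rm CAT(0)}.
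\end{lemma}

\begin{proof}
Convolve $g$ in finitely many charts, patch the results with a partition of unity, and average over the group. The resulting metrics converge to $g$ in $C^1$.

The curvature tensor is an affine function of the second derivatives of the metric, with coefficients that depend continuously on the $1$-jet. The terms in which the partition of unity, or $\psi$, is differentiated tend to zero uniformly. Hence the new curvature tensor at a point differs by $o(1)$ from an average of curvature tensors of $g$ at nearby points. This gives the curvature bounds.

Finally, suppose that $K_0=0$. The injectivity radii of the $g_i$ are locally bounded below. So balls of a fixed small radius are CAT$(\e_i)$, with $\e_i\to0$, and their limits are CAT(0) \cite[II.3.9]{BH}.
\end{proof}

\end{document}
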